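\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newcommand{\bC}{{\mathbb C}}
\newcommand{\bP}{{\mathbb P}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\ra}{\rightarrow}
\newcommand{\lra}{\longrightarrow}
\DeclareMathOperator{\gon}{gon}
\DeclareMathOperator{\covgon}{cov.gon}
\DeclareMathOperator{\irr}{irr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Tr}{Tr}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title[The gonality of curves covering two very general curves]{Deforming
pencils on correspondences: \\ the gonality of curves covering two very
general curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\section*{Introduction}

In this paper we use first order deformations to bound from below the
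gonality of a curve which covers two given curves. Our aim is to prove
a conjecture of Lazarsfeld and Martin, which we now recall.

Let $X$ and $Y$ be smooth projective curves over $\bC$, of genera
$g\geq 1$ and $h\geq 1$. Their {\em joint covering gonality}
$\covgon (X,Y)$, introduced in \cite{LM}, is the least gonality of an
irreducible curve $Z$ with non-constant maps to both $X$ and $Y$. One
such curve is a component of the fiber product of two pencils, so
\[
\max\{\gon (X),\gon (Y)\}\leq\covgon (X,Y)\leq\gon (X)\gon (Y).
\]
For general $X$ and $Y$ the left side is about $\frac12\max\{g,h\}$ and
the right side is about $\frac14 gh$. Conjecture C of \cite{LM} asserts
that the right side has the correct order of growth: there is a
constant $c>0$ such that
\[
\covgon (X,Y)\geq c\, gh
\]
whenever the pair $(X,Y)$ is very general.

Lazarsfeld and Martin show that the least {\em genus} of $Z$ has order
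$gh$, and that $\covgon (X,Y)=4$ for very general hyperelliptic curves
with $g\geq 2$, $h\geq 3$. For very general hypersurfaces they obtain a
lower bound which is additive in the degrees, and Hiault \cite{hiault}
treats hypersurfaces in products of projective spaces. For curves of
general moduli, no lower bound beyond the trivial one is obtained in
\cite{LM}. The problem is raised again in the survey \cite{CM}, as an
approach to the degree of irrationality of $X\times Y$. We know of no
earlier bound which grows faster than $g+h$. There are two
difficulties. The image of $Z$ in $X\times Y$ can be arbitrarily
singular, and it can break into a union of fibers when $X$ and $Y$ are
specialized.

Our method does not specialize the curves. A pencil $f:Z\ra\bP^1$ of
degree $k$ gives a map from $Z$ to the threefold $X\times
Y\times\bP^1$. If $(X,Y)$ is very general, this map follows every
deformation of $X$ and of $Y$. Schiffer variations at points $p\in X$
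and $q\in Y$ therefore give two normal vector fields along $Z$, with
poles over $p$ and over $q$. We contract them with the $3$-form
$\varphi\wedge df/f$, where $\varphi$ is a holomorphic $2$-form on
$X\times Y$ vanishing on $\{p\}\times Y$ and at the $2k$ zeros and poles
of $f$. The residue theorem gives a linear condition on the restriction
of $\varphi$ to $X\times\{q\}$. Using $\lfloor g/2\rfloor$ points $p$,
we obtain a matrix of rational functions of $q$. If it has maximal
rank, the $2k$ points impose at least $\lfloor g/2\rfloor\, h$
conditions on $2$-forms. If it does not, we show that
$k\geq\gon (X)\gon (Y)$.

The result is as follows.

\begin{theorem}\label{mainthm}
Let $(X,Y)$ be a very general pair of curves of genera $g\geq 2$ and
$h\geq 1$. If an irreducible curve $Z$ has non-constant maps to $X$ and
to $Y$, then
\[
\gon (Z)\geq\left\lfloor\frac g2\right\rfloor\cdot\frac{h+2}{2}.
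\]
\end{theorem}

It follows that the conjecture holds in all genera with $c=\frac14$,
and no larger constant is possible (Corollary \ref{corLM}). The same
lower bound holds for the degree of irrationality, in the sense of
\cite{BDELU}, of every variety dominating $X\times Y$ (Corollary
\ref{corirr}).

It is expected that $\irr (X\times Y)$ is exactly $\gon (X)\gon (Y)$
(see \cite{CM}). We prove this asymptotically, but we do not prove the
equality, either for $\irr (X\times Y)$ or for $\covgon (X,Y)$. When
$g$ and $h$ are even, for instance, our lower bound is
$(\gon (X)-1)\gon (Y)$.

Several of the ideas are classical. The model for the argument is the
infinitesimal proof of Petri's statement for pencils on a single general
curve (see \cite{AC}). The vanishing of traces of $2$-forms along a
rational family of zero-cycles is due to Mumford \cite{mumford}, and
its use on a surface varying in moduli to Voisin \cite{voisin}. The
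$1$-forms of Section \ref{sectimage} are adjoint forms of the kind
used by Collino and Pirola \cite{CP}. We prove directly the instances
of these ideas that we need.

Plan of the paper: Section \ref{sectZ} fixes the two fibers of $f$ with
which we work. In Section \ref{sectobs} we construct the normal vector
fields and study their dependence on $p$. In Sections \ref{sectimage}
and \ref{sectker} we examine the image and the kernel of the
restriction of $2$-forms to the two fibers, which proves Theorem
\ref{mainthm} in the case of maximal rank. Section \ref{sectiso} treats
the remaining case. The corollaries are deduced in Section
\ref{sectconsq}. The Appendix contains the genericity argument and a
lemma of linear algebra.

\section*{Notation and Conventions}

Curves are smooth, projective and irreducible over $\bC$. The gonality
of a singular curve is that of its normalization. We use the standard
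fact that $\gon (C')\geq\gon (C)$ if $C'$ dominates $C$.

Until Section \ref{sectconsq} we assume $g\geq 2$, and we put
\[
r:=\lfloor g/2\rfloor ,\qquad V:=H^0(K_X),\qquad S:=X\times Y,\qquad
W:=S\times\bP^1 .
\]
We identify $\omega\otimes\eta\in V\otimes H^0(K_Y)$ with the $2$-form
$\omega\wedge\eta$ on $S$ and with its pull-back to $W$.

At each point $p$ of $X$ or $Y$ we fix a local parameter $t_p$. The
value at $p$ of a differential regular at $p$ is taken with respect to
the appropriate power of $dt_p$.

The pair $(X,Y)$ is very general if it lies outside a countable union
of proper closed subsets of the product of the moduli spaces. We use
only the following three properties of such a pair.
\begin{enumerate}
\item[(G1)] The Brill--Noether theorem holds for $X$ and $Y$ (\cite{GH},
\cite{ACGH} Chapter V). Thus $h^0(L)h^1(L)\leq g$ for every line bundle
$L$ on $X$, and
\[
\gon (X)=\left\lfloor\frac{g+3}2\right\rfloor =g-r+1,\qquad
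\gon (Y)=\left\lfloor\frac{h+3}2\right\rfloor\geq\frac{h+2}2 .
\]
\item[(G2)] $\Hom (JY,JX)=0$.
\item[(G3)] Given a map from a curve $Z$ to $W$ and first order
deformations $X_\epsilon$, $Y_\epsilon$ of $X$, $Y$, the map extends to
a map $Z_\epsilon\ra X_\epsilon\times Y_\epsilon\times\bP^1$ over
$\bC [\epsilon ]/(\epsilon^2)$, for some first order deformation
$Z_\epsilon$ of $Z$.
\end{enumerate}
Properties (G2) and (G3) are justified in Appendix \ref{generic}.

Let $\cR$ be the space of rational quadratic differentials on $X$. To a
linear map $\theta :V\ra\cR$ we attach the alternating map
\[
\delta\theta (\omega ,\omega '):=\theta (\omega )\,\omega '-\theta
(\omega ')\,\omega ,
\]
whose values are rational cubic differentials. A subspace of $V$ is
{\em isotropic} for $\theta$ if $\delta\theta$ vanishes on it. This
means that the rational $1$-form $\theta (\omega )/\omega$ is the same
for all its non-zero elements $\omega$. Hence two isotropic subspaces
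with non-zero intersection have isotropic sum. Also,
\begin{equation}\label{eqdelta}
\hbox{if $\delta\theta =0$, then $\theta$ is either zero or injective,}
\end{equation}
because $\theta$ is then multiplication by a rational $1$-form.

\section{The curve $Z$ and the fibers of its pencil}\label{sectZ}

Fix a curve $Z$ with non-constant maps
\[
a:Z\lra X,\qquad b:Z\lra Y,\qquad f:Z\lra\bP^1 ,
\]
and let $k$ be the degree of $f$. We have to prove that
$k\geq r(h+2)/2$. For $u\in\bP^1$ let $D_u$ be the set $f^{-1}(u)$.

\begin{lemma}\label{lemfibers}
For general $u$ we have $\# a(D_u)\geq\gon (X)$ and $\#
b(D_u)\geq\gon (Y)$. Moreover, all the fibers of $b:D_u\ra b(D_u)$ have
the same cardinality $e$, so that $k\geq e\gon (Y)$.
\end{lemma}

\begin{proof}
Let $Z'$ be the normalization of the image of $(b,f):Z\ra
Y\times\bP^1$, and let $e$ be the degree of $Z\ra Z'$. For general $u$,
the fiber of $Z'\ra\bP^1$ over $u$ is reduced and maps bijectively to
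$b(D_u)$, and each of its points has $e$ preimages in $Z$. Since $Z'$
dominates $Y$, we have $\# b(D_u)\geq\gon (Z')\geq\gon (Y)$. The same
argument applies to $a$.
\end{proof}

\subsection{}\label{normalize}
Let $Z^\circ\subset Z$ be the open set where $f$ is unramified. We
choose the coordinate $u$ on $\bP^1$ so that $0$ and $\infty$ are two
general points. We may then assume that
\begin{enumerate}
\item Lemma \ref{lemfibers} holds for $D_0$ and $D_\infty$,
\item $b$ is unramified at the points of $D_0\cup D_\infty$,
\item $b^{-1}(b(D_0\cup D_\infty ))\subset Z^\circ$,
\item $b(D_0)\cap b(D_\infty )=\emptyset$.
\end{enumerate}
In particular $f$ is a rational function with $k$ simple zeros and $k$
simple poles.

\section{The obstruction map and the normal vector fields}\label{sectobs}

\subsection{}
Put $\psi :=(a,b,f):Z\ra W$. Let $N$ be the cokernel of
$d\psi :T_Z\ra\psi^*T_W$ modulo its torsion. It is a vector bundle of
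rank $2$. On $Z^\circ$ the map $T_Z\ra f^*T_{\bP^1}$ is an isomorphism,
so the natural map
\begin{equation}\label{eqsplit}
a^*T_X\oplus b^*T_Y\lra N
\end{equation}
is an isomorphism there. For a section $n$ of $N$ over $Z^\circ$ we
write $n=(n',n'')$ accordingly.

Pull-back, followed by (\ref{eqsplit}), defines the obstruction map
\[
\nu :H^1(T_X)\oplus H^1(T_Y)\lra H^1(N).
\]
By (G3), for each class $\xi$ on the left there is $\zeta\in H^1(T_Z)$
such that $\psi^*\xi =d\psi (\zeta )$ in $H^1(\psi^*T_W)$. Therefore
\[
\nu =0.
\]

\subsection{}\label{defn}
We compute $H^1$ with repartitions, as in \cite{serre} Chapter II. A
repartition of $T_X$ is a family $\pi =(\pi_p)_{p\in X}$ of rational
vector fields such that $\pi_p$ is regular at $p$ for all but finitely
many $p$. We call it regular if this holds for all $p$. A rational
vector field is regarded as a constant family. Then $H^1(T_X)$ is the
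space of repartitions modulo the regular ones and the constant ones,
and similarly for any vector bundle on a curve.

The vanishing of $\nu$ says that, for each $\pi$, there is a rational
section $n(\pi )$ of $N$ such that
\begin{equation}\label{eqn}
a^*\pi_{a(z)}-n(\pi )\hbox{ is regular at $z$, for every $z\in Z$.}
\end{equation}
We take $n(\pi )=0$ if $\pi$ is regular, and $n(v)=a^*v$ if $v$ is a
rational vector field. These two spaces of repartitions have zero
intersection because $H^0(T_X)=0$. By making choices on a basis of a
complement to their sum, we may assume that $n(\pi )$ is linear in
$\pi$.

The Schiffer variation at $p\in X$ is the repartition equal to
$t_p^{-1}\partial /\partial t_p$ at $p$ and to $0$ elsewhere. Let $n_p$
be the corresponding rational section of $N$. It is regular outside
$a^{-1}(p)$.

In the same way, for each $q\in Y$ there is a rational section $m_q$ of
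$N$, regular outside $b^{-1}(q)$, such that $m_q-b^*(t_q^{-1}\partial
/\partial t_q)$ is regular along $b^{-1}(q)$.

\begin{lemma}\label{lemQ}
Let $z\in Z^\circ$ and $x=a(z)$. There is an element
\[
Q_z=(Q'_z,Q''_z)\in H^0(2K_X+x)\otimes (T_xX\oplus T_{b(z)}Y)
\]
such that
\begin{enumerate}
\item $n_p(z)=-Q_z(p)$ for all $p\neq x$,
\item $Q''_z$ is regular, and the polar part of $Q'_z$ at $x$ is
$t_x^{-1}dt_x^2\otimes\partial /\partial t_x$.
\end{enumerate}
\end{lemma}

\begin{proof}
By (\ref{eqn}) we have a linear map
\[
\pi\longmapsto\big( a^*\pi_x-n(\pi )\big) (z)\in T_xX\oplus T_{b(z)}Y.
\]
It vanishes on rational vector fields, and on regular repartitions with
$\pi_x(x)=0$. So it factors through $H^1(T_X(-x))$. By Serre duality it
has the form $\pi\mapsto\sum_p\Res_p(\pi_pQ_z)$, with $Q_z$ in the space
indicated. The Schiffer variation at $p\neq x$ gives (1). A regular
$\pi$ gives $\Res_x(\pi_xQ_z)=(\pi_x(x),0)$, which is (2).
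\end{proof}

\subsection{}\label{deftheta}
For $z\in Z^\circ$ and $x=a(z)$, contracting $Q'_z$ with the cotangent
vector $\omega_x$ defines a linear map of rank one
\[
\theta_z:V\lra H^0(2K_X+x)\subset\cR ,\qquad\theta_z(\omega ):=\langle
\omega_x,Q'_z\rangle .
\]
The polar part of $\theta_z(\omega )$ is $\omega (x)\, t_x^{-1}dt_x^2$.
It depends on $z$ only through $x$. By Lemma \ref{lemQ},
\begin{equation}\label{eqtheta}
\theta_z(\omega )(p)=-\langle a^*\omega ,n'_p\rangle (z)\qquad (p\neq x).
\end{equation}
For fixed $\omega$ and $p$, the right side is a regular function of
$z\in Z^\circ\setminus a^{-1}(p)$.

\begin{lemma}\label{lemregular}
The assignment $z\mapsto\delta\theta_z$ is a morphism from $Z^\circ$ to
the vector space $\Hom (\Lambda^2V,H^0(3K_X))$.
\end{lemma}

\begin{proof}
The polar parts of $\theta_z(\omega )\omega '$ and $\theta_z(\omega
')\omega$ agree, so $\delta\theta_z$ has values in $H^0(3K_X)$. Given
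$z_0\in Z^\circ$, choose $6g-5$ distinct points of $X$ different from
$a(z_0)$. Evaluation at these points is injective on $H^0(3K_X)$. By
(\ref{eqtheta}), the values of $\delta\theta_z(\omega ,\omega ')$ at
these points are regular functions of $z$ near $z_0$.
\end{proof}

\section{The image of the restriction of $2$-forms to a fiber of $f$}
\label{sectimage}

Let $P=p_1+\ldots +p_r$ be a sum of $r$ distinct points of $X$. For
$u=0,\infty$ we have the restriction map
\[
\rho_u:H^0(K_X-P)\otimes H^0(K_Y)\lra\bigoplus_{z\in D_u}K_S|_{(a(z),b(z))}
\cong\bC^k .
\]

\begin{lemma}\label{lemimage}
If $P$ is general, then $\rho_0$ and $\rho_\infty$ have rank at most
$k-r$.
\end{lemma}

\begin{proof}
We treat $\rho_0$. For $\rho_\infty$ one replaces $f$ by $1/f$. We may
assume that $P$ does not meet $a(D_0)$.

Let $\varphi\in H^0(K_X-P)\otimes H^0(K_Y)$. Contraction with $\varphi$,
followed by restriction to $T_Z$, is a map $\psi^*T_W\ra K_Z$. It kills
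$T_Z$ and its target is torsion free, so it factors through $N$. Let
$\alpha_i$ be the image of $n_{p_i}$. This $1$-form is holomorphic,
since $\varphi$ is divisible by $t_{p_i}$ along $\{p_i\}\times Y$.

For $z\in D_0$ let $\tau_z=(\tau '_z,\tau ''_z)\in T_{a(z)}X\oplus
T_{b(z)}Y$ be the image of the tangent vector of $Z$ dual to $df$. The
residue theorem for $\alpha_i/f$ gives
\[
\sum_{z\in D_0}\varphi\big( n_{p_i}(z)\wedge\tau_z\big) =0.
\]
Put $c_z:=Q_z\wedge\tau_z$. By Lemma \ref{lemQ} (1), the image of
$\rho_0$ is annihilated by the $r$ vectors $(c_z(p_i))_{z\in D_0}$. It
remains to see that these are independent.

After trivializing the line $T_{a(z)}X\otimes T_{b(z)}Y$, we may regard
$c_z=Q'_z\tau ''_z-\tau '_zQ''_z$ as an element of $H^0(2K_X+a(z))$. We
have $\tau ''_z\neq 0$ by \ref{normalize} (2), so $c_z$ has a pole at
$a(z)$ by Lemma \ref{lemQ} (2). Since $\# a(D_0)\geq\gon (X)>r$, there
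are $z_1,\ldots ,z_r\in D_0$ with distinct images in $X$. The $c_{z_j}$
have distinct poles, hence are linearly independent. Therefore
$\det (c_{z_j}(p_i))\neq 0$ for general $P$.
\end{proof}

\section{The kernel of the map $\rho_0\oplus\rho_\infty$}\label{sectker}

\subsection{}
Fix a non-zero $\eta_0\in H^0(K_Y)$, and consider the rational function
\[
w:=\frac{df}{f\; b^*\eta_0}
\]
on $Z$. Let $Y^\circ$ be the set of $q\in Y$ such that $\eta_0(q)\neq
0$, the map $b$ is unramified over $q$, and $b^{-1}(q)\subset
Z^\circ\setminus (D_0\cup D_\infty )$. For $q\in Y^\circ$ define
\[
\Theta_q:=\sum_{z\in b^{-1}(q)}w(z)\,\theta_z\; :\; V\lra\cR .
\]
By (\ref{eqtheta}), for fixed $\omega$ and $p$ the value
$\Theta_q(\omega )(p)$ is a regular function of $q\in Y^\circ\setminus
b(a^{-1}(p))$.

For $\varphi =\sum\omega_l\otimes\eta_l\in V\otimes H^0(K_Y)$ and $q\in
Y^\circ$ we put $\varphi_q:=\sum\eta_l(q)\,\omega_l\in V$.

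\begin{lemma}\label{lemresidue}
Let $p\notin a(D_0\cup D_\infty )$. Suppose that $\varphi\in
H^0(K_X-p)\otimes H^0(K_Y)$ vanishes at $(a(z),b(z))$ for all $z\in
D_0\cup D_\infty$. Then
\[
\Theta_q(\varphi_q)(p)=0\qquad\hbox{for all }q\in Y^\circ\setminus
b(a^{-1}(p)).
\]
\end{lemma}

\begin{proof}
Consider the rational $3$-form $\Phi :=\varphi\wedge du/u$ on $W$. As a
section of $f^*K_{\bP^1}$, the form $du/u$ has simple poles along
$D_0\cup D_\infty$ and no others. These are cancelled by the zeros of
$\varphi$. So $\Phi$ defines a regular section of $\psi^*K_W$, and hence
a map
\[
\Lambda^2N\lra K_Z,\qquad n\wedge m\longmapsto\Phi (n,m,d\psi (\,\cdot\,
)).
\]
Let $\beta$ be the image of $n_p\wedge m_q$. It is a rational $1$-form
on $Z$, regular outside the disjoint sets $a^{-1}(p)$ and $b^{-1}(q)$.
It is also regular along $a^{-1}(p)$, because $\varphi$ is divisible by
$t_p$ there and $du/u$ is regular there.

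Let $z\in b^{-1}(q)$. Then $s:=t_q$ is a local parameter on $Z$ at $z$,
and the polar part of $m_q$ is represented by $(0,s^{-1}\partial
/\partial s,0)$ in $\psi^*T_W$. The vector $n_p(z)$ is represented by
$(n'_p(z),n''_p(z),0)$. Neither has a component along $\bP^1$, so
\[
\Res_z\beta =\varphi\big( n'_p(z),\partial /\partial s\big)\cdot
\frac{df}{f\, ds}(z)=\langle a^*\varphi_q,n'_p\rangle (z)\cdot w(z)\,
\eta_0(q).
\]
By (\ref{eqtheta}), the sum of these residues is $-\eta_0(q)\,
\Theta_q(\varphi_q)(p)$. The residue theorem says that it is zero.
\end{proof}

\begin{theorem}\label{thmmax}
Suppose that, for some $q_0\in Y^\circ$, the map $\Theta_{q_0}$ has no
isotropic subspace of dimension $g-r+1$. Then $k\geq r(h+2)/2$.
\end{theorem}

\begin{proof}
Choose $P=p_1+\ldots +p_r$ general. In particular it avoids the images
in $X$ of $D_0$, $D_\infty$ and $b^{-1}(q_0)$. By Lemma \ref{lemlinear}
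of the Appendix, the map
\[
B_q:H^0(K_X-P)\lra\bC^r,\qquad\omega\longmapsto\big(\Theta_q(\omega
)(p_i)\big)_{1\leq i\leq r}
\]
is surjective for $q=q_0$. Choose a subspace $V'\subset H^0(K_X-P)$ of
dimension $r$ on which $B_{q_0}$ is injective. The entries of $B_q$ are
regular near $q_0$, so $B_q$ is injective on $V'$ for general $q$.

Let $\varphi\in V'\otimes H^0(K_Y)$ be in the kernel of
$\rho_0\oplus\rho_\infty$. Lemma \ref{lemresidue}, applied to each
$p_i$, gives $B_q(\varphi_q)=0$ for general $q$. Hence $\varphi_q=0$ for
general $q$, and so $\varphi =0$. Thus $\rho_0\oplus\rho_\infty$ is
injective on a space of dimension $rh$. By Lemma \ref{lemimage},
\[
rh\leq 2(k-r).\qedhere
\]
\end{proof}

\section{The case where $\Theta_q$ has a large isotropic subspace}
\label{sectiso}

\subsection{Hypothesis}\label{hyp}
In this section we assume that, for every $q\in Y^\circ$, the map
$\Theta_q$ has an isotropic subspace of dimension $g-r+1$.

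We first replace $\Theta_q$ by a map of small rank whose poles do not
move with $q$.

\begin{lemma}\label{lemlift}
There are an effective divisor $\Delta$ on $X$ of degree at most $r-1$
and a rational map $q\mapsto L_q$ from $Y$ to $\Hom (V,H^0(2K_X+\Delta
))$ such that, for general $q$, the rank of $L_q$ is at most $r-1$ and
$\delta L_q=\delta\Theta_q$.
\end{lemma}

\begin{proof}
By Lemma \ref{lemregular}, $\delta\Theta_q$ is a regular function of
$q\in Y^\circ$ with values in $\Hom (\Lambda^2V,H^0(3K_X))$. So the
pairs $(q,I)$, with $I$ isotropic for $\Theta_q$ and of a given
dimension, form a closed subset of the product of $Y^\circ$ with a
Grassmannian. Let $m\geq g-r+1$ be the largest dimension of an isotropic
subspace for general $q$. As $2m>g$, two isotropic subspaces of
dimension $m$ meet, and their sum is isotropic. So for general $q$ there
is exactly one, say $I_q$, and it depends rationally on $q$.

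Let $\Delta_q$ be the base divisor of $I_q\subset H^0(K_X)$, and let $d$
be its degree for general $q$. We have $h^1(\Delta_q)\geq m>g/2$. By
(G1) this forces $h^0(\Delta_q)=1$, and then Riemann--Roch gives
\[
d=g-h^1(\Delta_q)\leq r-1.
\]
The class of $\Delta_q$ defines a morphism $Y\ra\Pic^d(X)$, which is
constant by (G2). Since $h^0(\Delta_q)=1$, the divisor $\Delta_q$ itself
is a constant $\Delta$ for general $q$.

The rational $1$-form $\lambda_q:=\Theta_q(\omega_0)/\omega_0$ is the
same for all non-zero $\omega_0\in I_q$. Put
\[
L_q(\omega ):=\Theta_q(\omega )-\lambda_q\,\omega
=\frac{\delta\Theta_q(\omega ,\omega_0)}{\omega_0}.
\]
Then $\delta L_q=\delta\Theta_q$. Also $L_q$ kills $I_q$, so its rank is
at most $g-m\leq r-1$. The numerator above is holomorphic and $\omega_0$
is arbitrary in $I_q$, so $L_q(\omega )\in H^0(2K_X+\Delta )$. Choosing
$\omega_0$ to depend rationally on $q$, we see that $L_q$ does too.
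\end{proof}

\begin{theorem}\label{thmiso}
Under Hypothesis \ref{hyp} we have $k\geq\gon (X)\gon (Y)$.
\end{theorem}

\begin{proof}
Since $\# a(D_0)\geq\gon (X)>\deg\Delta$, there is $z_0\in D_0$ such
that $x:=a(z_0)$ is not in $\Delta$. Put $y:=b(z_0)$ and $E:=D_0\cap
b^{-1}(y)$. The set $E$ has $e$ elements, with $e$ as in Lemma
\ref{lemfibers}. It suffices to prove that $e\geq\gon (X)$.

By the definition of $\Theta_q$, we have an equality of vector valued
rational $1$-forms on $Y$
\[
\delta L\cdot\eta_0=\Tr_b\left(\delta\theta\cdot\frac{df}f\right) .
\]
By \ref{normalize} (3) and Lemma \ref{lemregular}, $\delta\theta$ is
regular along $b^{-1}(y)$. By \ref{normalize} (4), the poles of $df/f$
in $b^{-1}(y)$ are the points of $E$, and they are simple with residue
$1$. Hence $\delta L\cdot\eta_0$ has at most a simple pole at $y$, with
residue $\sum_{z\in E}\delta\theta_z$.

We claim that $L\cdot\eta_0$ also has at most a simple pole at $y$. We
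may assume that $L$ is not identically zero. The leading coefficient
$L^0$ of the Laurent expansion of $L\cdot\eta_0$ at $y$ is non-zero, and
it has rank at most $r-1<g$, being a limit of maps of such rank. By
(\ref{eqdelta}), $\delta L^0\neq 0$. So $L\cdot\eta_0$ and $\delta
L\cdot\eta_0$ have the same order at $y$, which proves the claim.

Consequently the residue $L^*$ of $L\cdot\eta_0$ at $y$ is a map
$V\ra H^0(2K_X+\Delta )$ of rank at most $r-1$, and
\[
\mu :=\sum_{z\in E}\theta_z-L^*
\]
satisfies $\delta\mu =0$.

Choose $\omega\in V$ with $\omega (x)\neq 0$. The differential
$L^*(\omega )$ is regular at $x$, and so is $\theta_z(\omega )$ if
$a(z)\neq x$. By \ref{deftheta}, the $\theta_z(\omega )$ with $a(z)=x$
all have the same non-zero polar part at $x$, and $z_0$ is such a point.
So $\mu (\omega )$ has a pole at $x$, and $\mu\neq 0$. By
(\ref{eqdelta}), $\mu$ is injective. Since each $\theta_z$ has rank one,
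we obtain $g\leq e+r-1$, that is,
\[
e\geq g-r+1=\gon (X).\qedhere
\]
\end{proof}

\subsection{}
By (G1) we have $\gon (X)\gon (Y)\geq r(h+2)/2$. Since one of Theorems
\ref{thmmax} and \ref{thmiso} always applies, Theorem \ref{mainthm} is
proved.

\section{Some consequences of Theorem \ref{mainthm}}\label{sectconsq}

\begin{corollary}\label{corLM}
For a very general pair of curves of genera $g,h\geq 1$,
\[
\frac{gh}4\leq\covgon (X,Y)\leq\frac{(g+3)(h+3)}4 .
\]
In particular, Conjecture C of \cite{LM} holds, and its optimal constant
is $\frac14$.
\end{corollary}

\begin{proof}
The upper bound comes from the fiber product of two pencils of minimal
degree. For the lower bound we may assume $g\geq h$, and the case $g=1$
is trivial. If $g\geq 2$, Theorem \ref{mainthm} gives
\[
4\covgon (X,Y)\geq (g-1)(h+2)=gh+(g-h)+(g-2)\geq gh.\qedhere
\]
\end{proof}

The degree of irrationality $\irr (T)$ of an irreducible variety $T$ of
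dimension $n$ is the least degree of a dominant rational map
$T\dashrightarrow\bP^n$.

\begin{corollary}\label{corirr}
Let $(X,Y)$ be as in Corollary \ref{corLM}. Every variety $T$ with a
dominant rational map to $X\times Y$ satisfies $\irr (T)\geq\covgon
(X,Y)\geq gh/4$. In particular,
\[
\frac{\irr (X\times Y)}{\gon (X)\gon (Y)}\lra 1\qquad\hbox{as }\min\{
g,h\}\ra\infty .
\]
\end{corollary}

\begin{proof}
Passing to a smooth projective model, we may assume that $T\ra X\times
Y$ and a map $\sigma :T\ra\bP^n$ of degree $\irr (T)$ are morphisms. By
Bertini's theorem, the preimage $Z$ of a general line is a smooth
irreducible curve, and $\gon (Z)\leq\irr (T)$. If $F$ is a general fiber
of $T\ra X$, then $\sigma$ is generically finite on $F$, so $Z\cdot
F>0$. Hence $Z$ dominates $X$, and likewise $Y$. This proves the first
assertion. For the second, the product of two pencils gives $\irr
(X\times Y)\leq\gon (X)\gon (Y)$.
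\end{proof}

\section{Appendix}

\subsection{The properties (G2) and (G3)}\label{generic}

Let $M$ be the product of the fine moduli spaces of curves of genera $g$
and $h$ with level structure (with a marked point if $h=1$). It is
smooth, and its tangent space at $(X,Y)$ is $H^1(T_X)\oplus H^1(T_Y)$.

For (G2), the locus where $\Hom (JY,JX)\neq 0$ is a countable union of
closed subsets of $M$. It is not everything: a very general jacobian is
simple, and an isogeny class contains only countably many jacobians.

For (G3), the curves of a given genus all occur in one family over a
base of finite type. By the existence of relative $\Hom$ schemes, the
maps $Z\ra X\times Y\times\bP^1$, for all $Z$, $X$ and $Y$, occur in
families over countably many schemes of finite type over $M$. Stratify
the reductions of these schemes by smooth varieties $H_i$. By generic
smoothness, there is a dense open subset $M_i\subset M$ over which
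$H_i\ra M$ is smooth, possibly with empty fibers. Suppose that $(X,Y)$
lies in every $M_i$. Any map $Z\ra W$ corresponds to a point of some
$H_i$ over $(X,Y)$, and every tangent vector to $M$ lifts to $H_i$ at
this point. The lift gives the required deformation.

\subsection{Evaluation at general points}

The following lemma was used in the proof of Theorem \ref{thmmax}.

\begin{lemma}\label{lemlinear}
Let $\theta :V\ra\cR$ be a linear map with no isotropic subspace of
dimension $g-r+1$. Then, for general $p_1,\ldots ,p_r\in X$, the map
\[
H^0(K_X-p_1-\ldots -p_r)\lra\bC^r,\qquad\omega\longmapsto\big(\theta
(\omega )(p_i)\big)_{1\leq i\leq r}
\]
is surjective.
\end{lemma}

\begin{proof}
Let $U\subset X$ be the open set on which all the $\theta (\omega )$ are
regular. For $p\in U$ define
\[
e_p:V\lra\bC^2,\qquad e_p(\omega ):=\big(\omega (p),\theta (\omega
)(p)\big) .
\]
Call $P=(p_1,\ldots ,p_s)\in U^s$ {\em good} if $(e_{p_1},\ldots
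,e_{p_s}):V\ra\bC^{2s}$ is surjective, and write $V(P)$ for the kernel
of this map. Being good is an open condition, so it is enough to find a
good $r$-tuple.

Suppose there is none, and let $s<r$ be the largest length of a good
tuple (the empty tuple is good). For a good $s$-tuple $P$ we have $\dim
V(P)=g-2s\geq 2$. By the maximality of $s$, every $e_p$ has rank at most
one on $V(P)$. This says that $\delta\theta$ vanishes on $V(P)$. Being
non-zero and isotropic, $V(P)$ lies in a unique maximal isotropic
subspace $I(P)$.

Let $P'$ be a good $s$-tuple obtained from $P$ by replacing one entry by
a point $p'$. Then $V(P)\cap V(P')$ contains $V(P)\cap\ker e_{p'}$,
which has dimension at least $g-2s-1\geq 1$. Hence $I(P)=I(P')$. One can
pass from a general $s$-tuple to another by changing one entry at a
time, through good tuples. So $I(P)$ is a fixed subspace $I$ for general
$P$.

Now $V(P)\subset I\cap H^0(K_X-p_1-\ldots -p_s)$. For general $P$ the
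right side has dimension $\max\{0,\dim I-s\}$. Therefore
\[
\dim I\geq (g-2s)+s\geq g-r+1,
\]
contrary to the hypothesis.
\end{proof}

\end{document}
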